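\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Optimal damping for degenerate hypersurfaces]{Fourier restriction with optimal damping for degenerate hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We adapt the degeneracy locating principle of Li and Yang to determine which powers of the Gaussian curvature $\kappa$ restore Fourier extension estimates on arbitrary hypersurfaces in $\R^{n+1}$. If $q\ge 2(n+2)/n$ and $q\ge (n+4)s'/n$, then the $L^s\to L^q$ estimate with weight $|\kappa|^\alpha$ holds on all compact smooth hypersurfaces if and only if $\alpha>1/(nq)$. This covers the whole Stein--Tomas range for bounded data, and $q\ge 2+8/n$ for $L^2$ data. We also obtain affine restriction estimates that are uniform over real algebraic hypersurfaces of bounded degree.
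\end{abstract}

\maketitle

\section{Introduction}

The Stein--Tomas theorem requires the Gaussian curvature $\kappa$ of a hypersurface to stay away from zero. When $\kappa$ vanishes, one may hope to keep the same Lebesgue exponents by damping the surface measure with a power of $|\kappa|$. This idea goes back to Sj\"olin \cite{Sj} for plane curves and to Sogge and Stein \cite{SS} in higher dimensions. The basic question is how much damping is needed.

In $\R^3$ the answer is due to Li \cite{Li}, following work on homogeneous surfaces \cite{CKZ}. In higher dimensions, sharp results have required extra structure or a smaller range of exponents. Stovall \cite{Sto} treats rotationally symmetric polynomial graphs. Lee and Oh \cite{LO} treat convex analytic hypersurfaces of finite type in $\R^4$ and $\R^5$. They rely on the Fourier decay of $|\kappa|^{1/2}d\sigma$, whose optimal form fails from $\R^6$ onwards \cite{CDMM}. Oberlin's theorem \cite{Ob} holds in all dimensions under a multiplicity hypothesis, but only for extension exponents $q>4$, whereas the Stein--Tomas exponent in $\R^{n+1}$ is $2+4/n$.

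In this paper we find the optimal damping order for all smooth hypersurfaces in all dimensions, throughout the Stein--Tomas range of $q$, for a range of data that includes $L^q$ and $L^\infty$ (see Theorem \ref{thm:smooth}). We assume neither convexity nor finite type.

Our starting point is the way Li and Yang \cite{LY} use their degeneracy locating principle \cite{LY2}. They set aside the region where the Hessian determinant is large, decouple the rest, rescale each piece to a member of the same class, and repeat. For general hypersurfaces beyond $\R^4$ their result is conditional, because it appeals to a classification of polynomials with vanishing Hessian. We apply their scheme directly to the extension operator, in the larger class of real algebraic hypersurfaces under all affine maps. There, sublevel sets and totally degenerate graphs both appear as limit sets, and no classification is needed.

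\subsection{Formulation of the damping problem}
Throughout, $n\ge2$, $1<s\le\infty$, $2\le q<\infty$, $1/s+1/s'=1$, and $q_0:=2(n+2)/n$. A smooth hypersurface $\Sigma\sub\R^{n+1}$ has Gaussian curvature $\kappa$, surface measure $\sigma$ and affine surface measure $d\mu=|\kappa|^{1/(n+2)}d\sigma$.

\begin{defn}
For $\alpha\ge0$, put
\[
\cE_\Sigma g(x)=\int_\Sigma e^{ix\cdot\zeta}g(\zeta)|\kappa(\zeta)|^\alpha\,d\sigma(\zeta).
\]
For a Borel set $A\sub\Sigma$, let $\cN(\Sigma,A)=\cN_{s,q,\alpha}(\Sigma,A)$ be the least constant such that
\[
\|\cE_\Sigma g\|_{L^q(\R^{n+1})}\le\cN(\Sigma,A)\,\|g\|_{L^s(\sigma)}
\]
whenever $g$ vanishes outside $A$ and $g|\kappa|^\alpha$ is integrable.
\end{defn}

If $A$ is compact and $\kappa\ne0$ on $A$, then $\cN(\Sigma,A)<\infty$ for $q\ge q_0$ and $q\ge\frac{n+2}{n}s'$, by the Stein--Tomas theorem and interpolation.

\begin{prob}\label{prob}
Let $q\ge q_0$ and $q\ge\frac{n+2}{n}s'$. For which $\alpha$ is $\cN(\Sigma,A)$ finite for every smooth $\Sigma$ and every compact $A\sub\Sigma$?
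\end{prob}

Scaling suggests the threshold $1/(nq)$. For $s=2$ and $q=q_0$, this prediction is the non-endpoint form of the $L^2$ affine restriction problem; see the introduction of \cite{LO}.

\subsection{Main results}
We work in the range
\begin{equation}\label{eqn:range}
q\ge\frac{2(n+2)}{n},\qquad q\ge\frac{n+4}{n}\,s'.
\end{equation}
The second condition follows from the first when $s\ge q$.

\begin{thm}\label{thm:smooth}
Assume \eqref{eqn:range}. Then $\cN(\Sigma,A)<\infty$ for every smooth hypersurface $\Sigma\sub\R^{n+1}$ and every compact $A\sub\Sigma$ if and only if $\alpha>\frac1{nq}$.
\end{thm}

For $n=2$ the positive part is contained in \cite{Li}. To our knowledge it is new for every $n\ge3$.

By an \emph{algebraic hypersurface of degree at most $d$} we mean a set $\{P=0,\ \nabla P\ne0\}$, where $P$ is a real polynomial of degree at most $d$. Let $\B$ be the closed unit ball of $\R^{n+1}$.

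\begin{thm}\label{thm:algebraic}
Assume \eqref{eqn:range} and $\frac1{nq}<\alpha\le\frac1{(n+2)s'}$. Then every algebraic hypersurface $S$ of degree at most $d$ satisfies
\begin{equation}\label{eqn:algebraic}
\cN(S,S\cap\B)\le C(n,d,s,q,\alpha).
\end{equation}
\end{thm}

The choice $\alpha=\frac1{(n+2)s'}$ corresponds to the affine surface measure, so duality gives the following.

\begin{cor}\label{cor:affine}
Let $A$ be a compact subset of a smooth hypersurface in $\R^{n+1}$. Then
\begin{align*}
\|\hat u\|_{L^p(A,\mu)}&\le C\|u\|_{L^p(\R^{n+1})},&&1\le p\le\tfrac{2(n+2)}{n+4},\\
\|\hat u\|_{L^2(A,\mu)}&\le C\|u\|_{L^p(\R^{n+1})},&&1\le p\le\tfrac{2(n+4)}{n+8}.
\end{align*}
The same holds for $A=S\cap\B$, where $S$ is algebraic of degree at most $d$, with $C=C(n,d,p)$.
\end{cor}

We do not solve all of Problem \ref{prob}. The wedge $\frac{n+2}{n}s'\le q<\frac{n+4}{n}s'$ is left open, and it contains the point $(s,q)=(2,q_0)$ of the $L^2$ affine restriction problem. The loss comes from linear subspaces of indefinite quadrics, which rule out $\ell^2$ decoupling into caps. We also leave open the endpoint $\alpha=1/(nq)$ for algebraic hypersurfaces.

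\subsection{Beyond the Stein--Tomas exponent}
The proof transfers estimates from the nondegenerate case, and it continues to work somewhat below $q_0$.

\begin{defn}
We say that $R(s,q)$ holds if the following is true. Whenever $\varphi_k\to\varphi$ in $C^\infty$ near $\xi_0\in\R^n$ and $\det D^2\varphi(\xi_0)\ne0$, there is a ball $B$ centred at $\xi_0$ such that the extension operators of the graphs of $\varphi_k|_B$ are bounded from $L^s(B)$ to $L^q(\R^{n+1})$, uniformly for large $k$.
\end{defn}

The constant in the Stein--Tomas theorem is stable under small $C^\infty$ perturbations (see \cite[Chapter IX]{St}). Hence $R(s,q)$ holds under \eqref{eqn:range}.

\begin{defn}\label{defn:admissible}
Put $b=\min\{\frac12,\frac12(\frac1{s'}+\frac1q)\}$. The triple $(s,q,\alpha)$ is admissible if
\[
\frac1{nq}<\alpha\le\frac1{(n+2)s'}\qquad\text{and}\qquad 2\alpha>\frac{n+1}{q}-(n-1)b.
\]
\end{defn}

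\begin{thm}\label{thm:transfer}
If $(s,q,\alpha)$ is admissible and $R(s,q)$ holds, then \eqref{eqn:algebraic} holds for all $d$.
\end{thm}

Taking $s=\infty$ and $\alpha=\frac1{n+2}$, we obtain the following.

\begin{cor}\label{cor:beyond}
If $q>\frac{2(n+1)(n+2)}{n^2+n+2}$ and $R(\infty,q)$ holds, then
\[
\|\widehat{f\,d\mu}\|_{L^q}\le C(n,d,q)\|f\|_\infty
\]
for all $f$ on $S\cap\B$ and all algebraic $S$ of degree at most $d$.
\end{cor}

For odd $n$, the estimates of Bourgain and Guth \cite{BG} (see also \cite{HI}), with $\eps$-removal \cite{Tao}, give $R(\infty,q)$ for $q>\frac{2(n+3)}{n+1}$. This exponent lies strictly between the threshold of Corollary \ref{cor:beyond} and $q_0$, so the corollary is unconditional there. For recent progress on the nondegenerate problem in indefinite signature, see \cite{BHR,GLX}.

\subsection{Outline of the paper}
In Section \ref{sec:rescaling} we record how $\cN$ rescales and introduce thin sets. In Section \ref{sec:locating} we prove our version of the degeneracy locating principle. In Section \ref{sec:algebraic} we deduce Theorems \ref{thm:algebraic} and \ref{thm:transfer}. Section \ref{sec:flat} contains the decoupling inequalities. In Sections \ref{sec:smooth} and \ref{sec:sharp} we prove the two halves of Theorem \ref{thm:smooth}.

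\subsection{Notation}
\begin{enumerate}
\item We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$.
\item An ellipsoid is a set $\theta=T(\B)$, where $T$ is an affine bijection of $\R^{n+1}$. We write $|\theta|$ for the product of its semi-axes, and $a(\theta)$ for the product of the $n$ largest ones. If $\theta'$ is another ellipsoid, then
\begin{equation}\label{eqn:submult}
|T(\theta')|=|\theta||\theta'|,\qquad a(T(\theta'))\le a(\theta)a(\theta').
\end{equation}
\item We put $\|h\|_{C^M}=\max_{k\le M}\sup\|D^kh\|$, using operator norms of multilinear maps.
\item The facts on semialgebraic sets that we use can be found in \cite{BCR}.
\end{enumerate}

\section{Rescaling and thin sets}\label{sec:rescaling}

\subsection{Rescaling}
Define
\[
\gamma_1=n\alpha-\frac1q,\qquad\gamma_2=\frac1{s'}-(n+2)\alpha,\qquad\omega(\theta)=|\theta|^{\gamma_1}a(\theta)^{\gamma_2}.
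\]
For an admissible triple we have $\gamma_1>0$, $\gamma_2\ge0$ and $1/s+1/q<1$.

\begin{lem}\label{lem:rescale}
Suppose $\gamma_2\ge0$, and let $\theta=T(\B)$. Then for every Borel set $A\sub\Sigma$,
\[
\cN(\Sigma,A)\le\omega(\theta)\,\cN(T^{-1}\Sigma,T^{-1}A).
\]
\end{lem}
\begin{proof}
Let $\Sigma'=T^{-1}\Sigma$, let $L$ be the linear part of $T$, and let $J$ be the Jacobian of $T:\Sigma'\to\Sigma$. Then $J\le a(\theta)$, and the Gaussian curvature transforms by
\begin{equation}\label{eqn:covariance}
|\kappa_\Sigma\circ T|=|\theta|^nJ^{-(n+2)}|\kappa_{\Sigma'}|.
\end{equation}
The function $g'=(g\circ T)J^{1/s}$ has the same $L^s$ norm as $g$, and
\[
|\cE_\Sigma g(x)|=|\theta|^{n\alpha}\,\big|\cE_{\Sigma'}(g'J^{\gamma_2})(L^{\mathsf T}x)\big|.
\]
Taking $L^q$ norms gives the result.
\end{proof}

Note that \eqref{eqn:covariance} also says that $T$ multiplies $\mu$ by $|\theta|^{n/(n+2)}$.

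\begin{lem}\label{lem:mass}
If $S$ is algebraic of degree at most $d$, then $\int_{S\cap\B}|\kappa|^\beta d\sigma\lesssim_{n,d}1$ for $0\le\beta\le1$.
\end{lem}
\begin{proof}
The case $\beta=0$ follows from Crofton's formula. Each fibre of the Gauss map is semialgebraic of bounded complexity, so it has $O_{n,d}(1)$ isolated points. The area formula then gives the case $\beta=1$, and H\"older's inequality gives the rest.
\end{proof}

\subsection{The exponents}
For $0\le r\le n-1$, put
\[
\Gamma_r=\max\Big\{r\Big(\frac1{s'}-b\Big),\ \frac r{s'}-\frac{r+2}{q}\Big\}.
\]
This will be the decoupling exponent of a hypersurface with $r$ non-zero principal curvatures.

\begin{lem}\label{lem:exponents}
\begin{enumerate}
\item Under the hypotheses of Theorem \ref{thm:algebraic}, the triple $(s,q,\alpha)$ is admissible.
\item For every admissible triple there is $\nu\in(0,\gamma_1)$ such that
\begin{equation}\label{eqn:nu}
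r\gamma_2+(r+2)(\gamma_1-\nu)>\Gamma_r,\qquad0\le r\le n-1.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Let $h(r)=rb-\frac{r+2}{q}+2(n-r)\alpha$. This is affine in $r$, and $h(0)=2\gamma_1>0$. The last condition in Definition \ref{defn:admissible} reads $h(n-1)>0$, while \eqref{eqn:range} is equivalent to $h(n)\ge0$. This proves (1). For (2), note that
\[
r\gamma_2+(r+2)\gamma_1-\Gamma_r=\min\{h(r),\,2(n-r)\alpha\}>0,\qquad 0\le r\le n-1.\qedhere
\]
\end{proof}

\fbox{Notation} Until the end of Section \ref{sec:flat} we fix an admissible triple and a number $\nu$ as in \eqref{eqn:nu}. It is important that $\nu$ does not depend on $d$.

\subsection{Thin sets}
\begin{defn}\label{defn:system}
Let $0<\eta\le1/2$. An $\eta$-system is a finite family of disjoint Borel sets $U_j\sub\R^{n+1}$ and ellipsoids $\theta_j\supseteq U_j$, with semi-axes at most $1$, such that the following holds.
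\begin{enumerate}
\item We have $\sum_j|\theta_j|^{n/(n+2)}\le\eta$. In particular, $|\theta_j|\le1/2$.
\item For all finite complex measures $m_j$ concentrated on $U_j$,
\[
\Big\|\sum_j\widehat{m_j}\Big\|_{L^q}\le\eta\,\Big\|\Big(\frac{|\theta_j|^\nu}{\omega(\theta_j)}\|\widehat{m_j}\|_{L^q}\Big)_j\Big\|_{\ell^s}.
\]
\end{enumerate}
A compact set $Z$ is thin if for every $\eta$ there is an $\eta$-system such that $\bigcup_jU_j$ contains a neighbourhood of $Z$.
\end{defn}

\begin{lem}\label{lem:gluing}
Let $Z_1\sub Z$ be compact sets, with $Z_1$ thin. Suppose that every point of $Z\setminus Z_1$ has a thin compact neighbourhood in $Z$. Then $Z$ is thin.
\end{lem}
\begin{proof}
Two $\eta/2$-systems merge into an $\eta$-system: remove the sets of the first from those of the second, and use the triangle inequality. Hence finite unions of thin sets are thin. Compact subsets of thin sets are also thin.

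Given $\eta$, take an $\eta/2$-system covering an open set $V\supseteq Z_1$. By compactness, $Z\setminus V$ is contained in finitely many thin sets, so it is thin. Take an $\eta/2$-system covering a neighbourhood of it, and merge the two.
\end{proof}

We call a compact semialgebraic set \emph{flat} if it has empty interior and contains no smooth hypersurface with non-zero Gaussian curvature.

\begin{prop}\label{prop:flat}
Every flat set is thin.
\end{prop}

This is proved in Section \ref{sec:flat}. It concerns one fixed set at a time, and no uniformity is claimed.

\section{Locating the degeneracy}\label{sec:locating}

To reach smooth hypersurfaces later, we allow small perturbations of algebraic ones.

\begin{defn}
A hypersurface $\Sigma$ is $(M,\delta)$-close to degree $d$ if it is a relatively open subset of $\Psi(S)$, where $S$ is algebraic of degree at most $d$ and $\Psi$ is a smooth diffeomorphism of $\R^{n+1}$ with $\|\Psi-\mathrm{id}\|_{C^M}\le\delta$.
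\end{defn}

Suppose that $\theta=T(\B)$ has semi-axes at most $1$. The linear part of $T$ has norm at most $1$, and its inverse has norm at most $|\theta|^{-1}$. Conjugating $\Psi$ by $T$, we see that
\begin{equation}\label{eqn:close}
\Sigma\text{ is $(M,\delta)$-close}\implies T^{-1}\Sigma\text{ is $(M,\delta/|\theta|)$-close.}
\end{equation}

\begin{thm}[Degeneracy locating]\label{thm:locating}
Assume $R(s,q)$. For every $d$ there is an integer $M$ with the following property. If $\Sigma$ is $(M,1/M)$-close to degree $d$, then there is a $1/2$-system $(U_j,\theta_j)$ such that
\[
\cN\Big(\Sigma,\ (\Sigma\cap\B)\setminus\bigcup_jU_j\Big)\le M.
\]
\end{thm}

Combining this with Lemma \ref{lem:rescale} and the affine invariance of decoupling inequalities, we obtain the recursion that we will iterate.

\begin{cor}\label{cor:recursion}
Let $\theta=T(\B)$, and suppose that $T^{-1}\Sigma$ is $(M,1/M)$-close to degree $d$. Let $(U_j,\theta_j)$ be the system that Theorem \ref{thm:locating} gives for $T^{-1}\Sigma$. Then every Borel set $A\sub\Sigma\cap\theta$ satisfies
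\[
\cN(\Sigma,A)\le M\omega(\theta)+\frac12\max_j\frac{|\theta_j|^\nu}{\omega(\theta_j)}\,\cN(\Sigma,A\cap T(U_j)).
\]
\end{cor}

The rest of this section proves Theorem \ref{thm:locating}, assuming Proposition \ref{prop:flat}.

\subsection{The limit set}
Suppose that the theorem fails for $M=k$, for every $k$. Let $\Sigma_k\sub\Psi_k(S_k)$ be the corresponding counterexamples, with $S_k$ defined by $P_k$. Replacing $P_k$ by its squarefree part only enlarges $S_k$, so we may assume that $P_k$ is squarefree. After normalising the coefficients and passing to a subsequence, $P_k\to P\ne0$.

Choose orthonormal coordinates $(\xi,\tau)\in\R^n\times\R$ such that the top-degree parts of $P$ and of all the $P_k$ are non-zero on the $\tau$-axis. A generic choice will do. As polynomials in $\tau$, they then have constant leading coefficients. The discriminant $D_k(\xi)$ of $P_k$ in $\tau$ is a non-zero polynomial of degree at most $d^2$. Normalising again and passing to a subsequence, we have $D_k\to D\ne0$.

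Let $\tilde P$ be the squarefree part of $P$. Where $\partial_\tau\tilde P\ne0$, the zero set of $P$ is locally an analytic graph $\tau=\varphi(\xi)$. Let $Z$ be the set of points $(\xi,\tau)\in\B\cap\{P=0\}$ at which
\[
D(\xi)=0,\qquad\text{or}\quad\partial_\tau\tilde P(\xi,\tau)=0,\qquad\text{or}\quad\det D^2\varphi(\xi)=0.
\]
This set is compact and semialgebraic. The first two conditions define subsets of $\{P=0\}$ of dimension at most $n-1$, since $D$ and the discriminant of $\tilde P$ are non-zero. Hence $Z$ is flat, and therefore thin.

\subsection{Away from the limit set}
We claim that every $p=(\xi_0,\tau_0)\in\B\setminus Z$ has a neighbourhood $V$ such that
\begin{equation}\label{eqn:local}
\limsup_{k\to\infty}\cN(\Sigma_k,\Sigma_k\cap V)<\infty.
\end{equation}
If $P(p)\ne0$, then a small $V$ misses $\Sigma_k$ for large $k$.

Suppose $P(p)=0$. Choose a closed complex ball $\mathcal B$ centred at $\xi_0$ and a closed disc $\mathcal D$ centred at $\tau_0$ such that $D\ne0$ on $\mathcal B$, and such that for $\xi\in\mathcal B$ the only zero of $P(\xi,\cdot)$ in $\mathcal D$ is the interior point $\varphi(\xi)$. For large $k$ we have $D_k\ne0$ on $\mathcal B$. The roots of $P_k(\xi,\cdot)$ are then at most $d$ holomorphic functions of $\xi\in\mathcal B$, no two of which meet.

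Since $P_k\to P$, all zeros of $P_k$ in $\mathcal B\times\mathcal D$ satisfy $|\tau-\varphi(\xi)|=o(1)$. Thus a root that enters $\mathcal D$ stays there, and is uniformly within $o(1)$ of $\varphi$. By Cauchy's estimates, the same is true of its derivatives on a smaller ball. Moreover, a root $\psi$ that is real at one real point is real at all real points, because $\overline{\psi(\bar\xi)}$ is a root that meets $\psi$.

Consequently, near $p$ the set $S_k$ is a union of at most $d$ graphs converging to the graph of $\varphi$ in $C^\infty$. The same holds for $\Psi_k(S_k)$, since $\Psi_k\to\mathrm{id}$ in $C^\infty$. The curvatures of these graphs are uniformly bounded, and $\det D^2\varphi(\xi_0)\ne0$. So \eqref{eqn:local} follows from $R(s,q)$.

\subsection{Conclusion}
Take a $1/2$-system covering an open set $U\supseteq Z$. The compact set $\B\setminus U$ is covered by finitely many neighbourhoods as in \eqref{eqn:local}. Hence $\cN(\Sigma_k,(\Sigma_k\cap\B)\setminus U)$ is bounded for large $k$, and eventually it is at most $k$. This contradicts the choice of $\Sigma_k$. \qed

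\section{Degeneracy locating implies uniform restriction}\label{sec:algebraic}

In this section we prove Theorem \ref{thm:transfer}. Theorem \ref{thm:algebraic} then follows from Lemma \ref{lem:exponents}(1).

For each algebraic $S$ of degree at most $d$, fix a system $(U_j,\theta_j)$ as in Theorem \ref{thm:locating}, and write $\theta_j=T_j(\B)$. Each $T_j^{-1}S$ is again algebraic of degree at most $d$. Define remainders by
\[
R_0(S)=S\cap\B,\qquad R_{m+1}(S)=\bigcup_j\B\cap U_j\cap T_j\big(R_m(T_j^{-1}S)\big).
\]
These sets decrease with $m$. We claim that, for all $S$ and $m$,
\begin{equation}\label{eqn:remainder}
\mu(R_m(S))\le C_{n,d}2^{-m},\qquad\cN\big(S,(S\cap\B)\setminus R_m(S)\big)\le2M.
\end{equ{equation}

For $m=0$ this is Lemma \ref{lem:mass}. Assume \eqref{eqn:remainder} for some $m$. By the covariance of $\mu$ and Definition \ref{defn:system}(1),
\[
\mu(R_{m+1}(S))\le\sum_j|\theta_j|^{n/(n+2)}C_{n,d}2^{-m}\le C_{n,d}2^{-m-1}.
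\]
Let $A=(S\cap\B)\setminus R_{m+1}(S)$. The set $T_j^{-1}(A\cap U_j)$ lies in $\B$ and avoids $R_m(T_j^{-1}S)$. Lemma \ref{lem:rescale} therefore gives $\cN(S,A\cap U_j)\le2M\omega(\theta_j)$. Corollary \ref{cor:recursion} with $T=\mathrm{id}$ now gives $\cN(S,A)\le M+\frac12\cdot2M$. This proves the claim.

Finally, let $g\in L^s(S\cap\B)$, and let $g_m$ be its restriction to the complement of $R_m(S)$. By Lemma \ref{lem:mass}, $g|\kappa|^\alpha$ is integrable. The set $\bigcap_mR_m(S)$ is $\mu$-null, so $\kappa=0$ almost everywhere on it. By dominated convergence, $\cE_Sg_m\to\cE_Sg$ pointwise. Fatou's lemma and \eqref{eqn:remainder} give $\|\cE_Sg\|_{L^q}\le2M\|g\|_{L^s}$. \qed

\section{Decoupling for flat sets}\label{sec:flat}

In this section we prove Proposition \ref{prop:flat}. We use coordinates $(v,t,w)\in\R^r\times\R^{n-r}\times\R$, where $1\le r\le n-1$.

\subsection{Cylinders over quadrics}
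Let $H$ be an invertible symmetric $r\times r$ matrix of any signature, and let $C_0,K\ge1$. Let $v_i\in[-1,1]^r$ be $K^{-1}$-separated points, and put
\[
\Pi_i=\big\{(v,t,w):|v-v_i|\le C_0K^{-1},\ |w-\tfrac12Hv\cdot v|\le C_0K^{-2}\big\}.
\]
We use the $\ell^p$ decoupling theorem in the following standard form, where the variable $t$ is added by Fubini's theorem.

\begin{thm}[Bourgain--Demeter \cite{BD2}]\label{thm:BD}
Let $p=2(r+2)/r$. If each $F_i$ has Fourier support in $\Pi_i$, then
\[
\Big\|\sum_iF_i\Big\|_{L^p}\lesssim_{\eps,H,C_0}K^{\frac r{r+2}+\eps}\Big(\sum_i\|F_i\|_{L^p}^p\Big)^{1/p}.
\]
\end{thm}

\begin{lem}\label{lem:cylinder}
If each $F_i$ has Fourier support in $\Pi_i$, then
\[
\Big\|\sum_iF_i\Big\|_{L^q}\lesssim_{\eps,H,C_0}K^{\Gamma_r+\eps}\big\|(\|F_i\|_{L^q})_i\big\|_{\ell^s}.
\]
\end{lem}
\begin{proof}
In the variables $(v,w)$, each $\Pi_i$ lies in a parallelepiped of dimensions $O(K^{-1})\times\dots\times O(K^{-1})\times O(K^{-2})$ tangent to the quadric. Let $\psi_i(v,w)$ be an adapted bump function equal to $1$ on it. The multipliers $\psi_i(D)$ are uniformly bounded on all Lebesgue spaces, and their supports have bounded overlap.

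Consider $(F_i)\mapsto\sum_i\psi_i(D)F_i$ as a map from $\ell^s(L^q)$ to $L^q$, and record exponents by $(1/s,1/q)$. Its norm is $O(1)$ at $(\frac12,\frac12)$ and at $(1,0)$, and $O(K^r)$ at $(0,0)$. At $(\frac1p,\frac1p)$ it is $O(K^{r/(r+2)+\eps})$, by Theorem \ref{thm:BD}.

For $s\le q$ we have $\frac1{s'}-b=\frac12(\frac1{s'}-\frac1q)$. The Riesz--Thorin theorem gives the exponent $\frac r2(\frac1{s'}-\frac1q)$ on the triangle with vertices $(\frac12,\frac12),(1,0),(\frac1p,\frac1p)$. It gives the exponent $\frac r{s'}-\frac{r+2}{q}$ on the triangle with vertices $(0,0),(1,0),(\frac1p,\frac1p)$. These triangles cover the case $s\le q$. For $s>q$, apply the case $s=q$ and H\"older's inequality. This adds $r(\frac1q-\frac1s)$ to the exponent, which is exactly the change in $\Gamma_r$.
\end{proof}

\subsection{Hypersurfaces of constant rank}
\begin{prop}\label{prop:rank}
Let $\varphi$ be smooth near $0\in\R^n$, and suppose that $D^2\varphi$ has constant rank $r\le n-1$. Then $(0,\varphi(0))$ has a thin compact neighbourhood in the graph of $\varphi$.
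\end{prop}

If $r=0$, the graph is a hyperplane. We then use a single ellipsoid with semi-axes $1,\dots,1,\delta$ and let $\delta\to0$, which works because $\nu<\gamma_1$.

For $r\ge1$ we use the iteration of Pramanik and Seeger \cite{PS}, as in \cite[Section 8]{BD1} and \cite[Section 5]{LY}. See \cite{GO} for related decoupling inequalities.

\subsubsection{The ruling}
We first recall the classical ruling of such a graph (see \cite{HN}). After permuting coordinates, write $\xi=(u,t)\in\R^r\times\R^{n-r}$, with $H:=\varphi_{uu}(0)$ invertible. The partial Legendre transform $\varphi^*(z,t)=z\cdot u-\varphi(u,t)$, where $z=\varphi_u$, satisfies
\[
\varphi^*_z=u,\qquad\varphi^*_t=-\varphi_t,\qquad\varphi^*_{tt}=-(\varphi_{tt}-\varphi_{tu}\varphi_{uu}^{-1}\varphi_{ut}).
\]
The last expression vanishes, because the rank is $r$. So for fixed $z$, the point $u$ is affine in $t$ and $\nabla\varphi$ is constant. Labelling these affine leaves by their position $y$ at $t=0$, we obtain smooth local coordinates $(y,t)$ with
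\[
u=\Upsilon(y,t):=y+A(y)t,\qquad\nabla\varphi(\Upsilon(y,t),t)=\nabla\varphi(y,0).
\]

\subsubsection{The planks}
Let $K$ be a large integer to be chosen, and put $\rho=K^{-2}$. Subdivide $[-\rho,\rho)^r$ repeatedly into $K^r$ equal half-open cubes, so that the cubes of generation $i$ have side $\ell_i=2\rho K^{-i}$. Fix a last generation $N$. For a cube $Q$ of generation at most $N$, define
\[
\Omega(Q)=\big\{(u,t,\varphi(u,t)+c):u=\Upsilon(y,t),\ y\in Q,\ |t|\le\rho,\ |c|\le\rho\ell_N^2\big\}.
\]
The sets $\Omega(Q)$ of generation $N$ are disjoint. Their union contains a neighbourhood of the compact piece $Z_0$ of the graph given by $|y|,|t|\le\rho/2$, and $Z_0$ does not depend on $N$.

Let $Q$ have centre $y_Q$ and generation $i$. Let $L_Q$ be the first-order Taylor polynomial of $\varphi$ at $(y_Q,0)$. Introduce the affine coordinates
\[
v=u-\Upsilon(y_Q,t),\qquad t,\qquad w=\tau-L_Q(u,t).
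\]
This change of coordinates and its inverse have bounded linear parts. The function $\varphi-L_Q$ and its gradient vanish along the whole leaf $y=y_Q$. Taylor's formula in $u$ therefore shows that on $\Omega(Q)$,
\begin{equation}\label{eqn:approx}
v=y-y_Q+O(\rho\ell_i),\qquad w=\tfrac12Hv\cdot v+O(\rho\ell_i^2),
\end{equation}
with constants independent of $K,i,N$.

\subsubsection{Iteration}
Let $i<N$, and rescale $(v,w)$ to $(v/\ell_i,w/\ell_i^2)$. Since $\rho=K^{-2}$, \eqref{eqn:approx} shows that the sets $\Omega(Q')$, for the children $Q'$ of $Q$, lie in regions of the type considered in Lemma \ref{lem:cylinder}. The constant $C_0$ there does not depend on $K$.

By \eqref{eqn:nu} we may fix $\eps>0$ with
\[
\Gamma_r+3\eps\le r\gamma_2+(r+2)(\gamma_1-\nu).
\]
Now fix $K$ so large that each application of Lemma \ref{lem:cylinder} costs at most $K^{\Gamma_r+2\eps}$. After $N$ steps, for measures $m_Q$ concentrated on the sets $\Omega(Q)$ of generation $N$, we have
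\[
\Big\|\sum_Q\widehat{m_Q}\Big\|_{L^q}\le K^{N(\Gamma_r+2\eps)}\big\|(\|\widehat{m_Q}\|_{L^q})_Q\big\|_{\ell^s}.
\]

\subsubsection{Counting}
By \eqref{eqn:approx}, each such $\Omega(Q)$ lies in an ellipsoid $\theta_Q$ with
\[
|\theta_Q|\sim_KK^{-N(r+2)},\qquad a(\theta_Q)\lesssim_KK^{-Nr}.
\]
Its semi-axes are at most $1$ if $K$ was chosen large enough. Hence
\[
K^{N(\Gamma_r+2\eps)}\frac{\omega(\theta_Q)}{|\theta_Q|^\nu}\lesssim_KK^{-N\eps},\qquad
\sum_Q|\theta_Q|^{\frac n{n+2}}\lesssim_KK^{-\frac{2N(n-r)}{n+2}}.
\]
Both bounds tend to $0$ as $N\to\infty$. So for every $\eta$, the family $(\Omega(Q),\theta_Q)$ is an $\eta$-system once $N$ is large. Thus $Z_0$ is thin, which proves Proposition \ref{prop:rank}. \qed

\subsection{Proof of Proposition \ref{prop:flat}}
We induct on $m=\dim Z\le n$, the empty set being thin. Partition $Z$ into finitely many smooth semialgebraic cells, each of which is the graph of a smooth map over an open subset of a coordinate subspace. For each $m$-dimensional cell, select one component $\varphi$ of this map. After refining the partition, we may assume that $D^2\varphi$ has constant rank on each such cell.

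Regard $\varphi$ as a function of $n$ variables by adding $n-m$ dummy variables. The cell then lies in a smooth hypersurface of constant rank $r\le m$. If $m=n$, then $r<n$ because $Z$ is flat. So in all cases $r\le n-1$.

Let $Z_1$ be the union of the closures of the lower dimensional cells and the frontiers of the $m$-dimensional cells. It is flat and has dimension less than $m$, so it is thin. Near any point of $Z\setminus Z_1$, the set $Z$ coincides with a single $m$-dimensional cell. By Proposition \ref{prop:rank}, that point has a thin compact neighbourhood in $Z$. Lemma \ref{lem:gluing} completes the induction. \qed

\section{Smooth hypersurfaces}\label{sec:smooth}

In this section we prove the positive part of Theorem \ref{thm:smooth}. It suffices to treat the graph $\Sigma$ of a function $\phi\in C_c^\infty(\R^n)$, and the part $A$ of $\Sigma$ over the unit ball.

\fbox{Notation} Implicit constants in this section may depend on $\phi$ and on the exponents.

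\subsection{Dyadic decomposition}
For dyadic $\lambda<1$, let $A_\lambda=A\cap\{\lambda<|\kappa|\le2\lambda\}$, and let $A_1=A\cap\{|\kappa|>1\}$.

\begin{prop}\label{prop:dyadic}
Under the hypotheses of Theorem \ref{thm:algebraic}, we have $\cN(\Sigma,A_\lambda)\lesssim_\eps\lambda^{-\eps}$ for every $\eps>0$.
\end{prop}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:smooth} assuming Proposition \ref{prop:dyadic}]
By \eqref{eqn:range} we have $\frac1{nq}<\frac1{(n+2)s'}$. Given $\alpha>\frac1{nq}$, choose $\alpha_1<\alpha$ strictly between these two numbers. Then
\[
\cN_{s,q,\alpha}(\Sigma,A_\lambda)\lesssim\lambda^{\alpha-\alpha_1}\cN_{s,q,\alpha_1}(\Sigma,A_\lambda)\lesssim\lambda^{(\alpha-\alpha_1)/2},
\]
and we may sum over $\lambda$.
\end{proof}

\subsection{A crude estimate}
For the rest of the section we assume the hypotheses of Theorem \ref{thm:algebraic}.

\begin{lem}\label{lem:crude}
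For every ellipsoid $\theta$, we have $\cN(\Sigma,A_\lambda\cap\theta)\lesssim\lambda^{-5n}\omega(\theta)$.
\end{lem}
\begin{proof}
Let $\xi_0$ lie under $A_\lambda$ and put $H=D^2\phi(\xi_0)$, so that $\|H\|\lesssim1$ and $\|H^{-1}\|\lesssim\lambda^{-1}$. With $\rho=c\lambda^{3/2}$, consider the function
\[
u\mapsto\rho^{-2}\phi(\xi_0+\rho|H|^{-1/2}u).
\]
Its Hessian at $0$ has eigenvalues $\pm1$, and its derivatives of order $k\ge3$ are $O_k(c\lambda^{k-3})$. For small $c$, the Stein--Tomas theorem applies uniformly to its graph over the unit ball. The $L^2(\mu)\to L^{q_0}$ estimate is affinely invariant, and $O(\lambda^{-3n/2})$ such pieces cover $A_\lambda$. Hence
\begin{equation}\label{eqn:ST}
\|\widehat{f\,d\mu}\|_{L^{q_0}}\lesssim\lambda^{-3n/2}\|f\|_{L^2(\mu)}\qquad\text{for $f$ vanishing outside $A_\lambda$}.
\end{equation}
Take $f$ to be the indicator function of $A_\lambda\cap\theta$. Its extension has size $\sim\mu(A_\lambda\cap\theta)$ on a dual ellipsoid of volume $\sim|\theta|^{-1}$, so
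\[
\mu(A_\lambda\cap\theta)\lesssim\lambda^{-3n}|\theta|^{n/(n+2)}.
\]
Projecting to $\R^n$, we also have $\sigma(\Sigma\cap\theta)\lesssim a(\theta)$.

Define $s_0$ by $s_0'=\frac n{n+2}q$. Interpolate \eqref{eqn:ST} with the trivial $L^1\to L^\infty$ bound, and apply the result to $f=g|\kappa|^{\alpha-1/(n+2)}$. This gives
\[
\|\cE_\Sigma g\|_{L^q}\lesssim\lambda^{-3n/2}\big\|g|\kappa|^{\gamma_1/n}\big\|_{L^{s_0}(\sigma)}.
\]
We have $\frac1{s_0}=\frac1s+\frac{(n+2)\gamma_1}{n}+\gamma_2$. So for $g$ vanishing outside $A_\lambda\cap\theta$, H\"older's inequality bounds the last norm by
\[
\|g\|_{L^s}\,\mu(A_\lambda\cap\theta)^{(n+2)\gamma_1/n}\,\sigma(\Sigma\cap\theta)^{\gamma_2}\lesssim\lambda^{-3n}\omega(\theta)\|g\|_{L^s}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:dyadic}}
As in \cite{Li,LY}, we approximate by Taylor polynomials of high degree. Fix $\eps>0$ and an integer $d\ge5n^2/(\eps\nu)$, and let $M$ be given by Theorem \ref{thm:locating}. By Lemma \ref{lem:crude}, we may assume that $\lambda$ is small in terms of $\eps$ and $\phi$.

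Put $\rho=\lambda^{\eps/n}$. Cover $A$ by $O(\lambda^{-\eps})$ balls of radius $\rho$ centred on $\Sigma$. Let $T_0(\B)$ be one of them, where $T_0$ is a dilation followed by a translation. It suffices to prove that $A'=A_\lambda\cap T_0(\B)$ satisfies $\cN(\Sigma,A')\lesssim_\eps1$.

Over $|\xi|<2$, the hypersurface $T_0^{-1}\Sigma$ is the graph of $\rho^{-1}(\phi(\xi_0+\rho\xi)-\phi(\xi_0))$. This function differs from its Taylor polynomial of degree $d$ by a remainder whose $C^M$ norm is $O_{d,M}(\rho^d)$. Cut the remainder off and use it as a vertical displacement. This shows that the above piece of $T_0^{-1}\Sigma$ is $(M,\delta)$-close to degree $d$, with $\delta\lesssim_\eps\rho^d$. From now on we replace $\Sigma$ by the corresponding piece, which contains $A'$.

For an affine bijection $T$, define
\[
\mathcal M(T)=\frac{\cN(\Sigma,A'\cap T(\B))}{\omega(T(\B))}.
\]
By Lemma \ref{lem:crude}, we always have $\mathcal M(T)\lesssim\lambda^{-5n}$.

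Suppose $T=T_0T'$, where $\theta'=T'(\B)$ has semi-axes at most $1$ and $|\theta'|\ge M\delta$. By \eqref{eqn:close}, Corollary \ref{cor:recursion} applies to $T$. Write $\theta_j=T_j(\B)$ for the resulting ellipsoids. By \eqref{eqn:submult}, $\omega(TT_j(\B))\le\omega(T(\B))\,\omega(\theta_j)$, so
\[
\mathcal M(T)\le M+\frac12\max_j|\theta_j|^\nu\mathcal M(TT_j).
\]
Start with $T'=\mathrm{id}$, and at each step replace $T'$ by $T'T_j$ for a maximising $j$. Each step at least halves $|\theta'|$. So after finitely many steps, either the system is empty or $|\theta'|<M\delta$. In both cases,
\[
\mathcal M(T_0)\le2M+O\big((M\delta)^\nu\lambda^{-5n}\big)\lesssim_\eps1,
\]
since $\rho^{d\nu}\le\lambda^{5n}$. As $\omega(T_0(\B))\le1$, the proposition follows. \qed

\section{Sharpness of the damping order}\label{sec:sharp}

We finally prove necessity in Theorem \ref{thm:smooth}, using a variant of Sj\"olin's oscillating curve \cite{Sj}. Let $\chi\in C_c^\infty(\{|\xi|<2\})$ equal $1$ on the unit ball. For $j\ge1$ put
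\[
\xi^j=2^{-j}e_1,\qquad r_j=2^{-j-3},\qquad\Lambda_j=2^{j^2},\qquad h_j=e^{-\Lambda_j},
\]
and define
\[
\phi(\xi)=\sum_{j\ge1}h_j\,\chi\Big(\frac{\xi-\xi^j}{r_j}\Big)\sum_{i=1}^n\cos(\Lambda_j\xi_i).
\]
The summands have disjoint supports, and $\phi$ is smooth. On the ball $B_j=B(\xi^j,r_j)$ we have
\[
|\phi|\le nh_j,\qquad|\kappa|\sim(h_j\Lambda_j^2)^n\prod_{i=1}^n|\cos(\Lambda_j\xi_i)|.
\]

Let $g_j$ be the indicator function of the graph over $B_j$, so that $\|g_j\|_{L^s}\lesssim1$. Since $r_j\Lambda_j\to\infty$, for large $j$ we have $|\cE_\Sigma g_j|\gtrsim r_j^n(h_j\Lambda_j^2)^{n\alpha}$ on a box of volume $\sim r_j^{-n}h_j^{-1}$. If $0\le\alpha\le\frac1{nq}$, then, because $h_j\Lambda_j^2\le1$,
\[
\|\cE_\Sigma g_j\|_{L^q}\gtrsim r_j^n(h_j\Lambda_j^2)^{1/q}h_j^{-1/q}=r_j^n\Lambda_j^{2/q}\longrightarrow\infty.
\]
This completes the proof of Theorem \ref{thm:smooth}. \qed

The threshold cannot be lowered for polynomials either. For $\phi(\xi)=|\xi|^{2m}$, the same test over $|\xi|\le r$ gives the lower bound $r^{n+(2m-2)n\alpha-(n+2m)/q}$. If $\alpha<\frac1{nq}$ and $m$ is large, this is unbounded as $r\to0$.

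\end{document}
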